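\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\fa}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\hf}{\frac12}
\allowdisplaybreaks

\title{Self-repelling Brownian polymer, its order-preserving
discretization and superdiffusive exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
The self-repelling Brownian polymer is a diffusion driven by the gradient
of its own occupation measure convolved with a positive definite kernel
$V$. If $\hat V(p)$ behaves like $|p|^\al$ at the origin, scaling predicts
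a mean square displacement of order $t^{4/(3+\al)}$ in the one-dimensional
stationary regime. The bounds of Tarr\`es, T\'oth and Valk\'o lie strictly
on either side of this value. For $\al\ne0$ the interaction has long range
and there is no Ray--Knight description.

We prove the prediction, up to constant factors, for every $0<\al<1$. The
predicted lower bound is obtained in time-averaged form for all
$-1<\al<1$. Following Funaki and Quastel, we approximate the dynamics in a
way that preserves a Gaussian measure exactly and control the error under
time average. The smearing kernel can be chosen so that the approximating
walk is monotone in its starting point, and this determines the exponent.
\end{abstract}

\section{Introduction and main results}

The self-repelling Brownian polymer is the solution of the stochastic
differential equation with memory
\begin{equation}\label{eq:X}
dX_t=dB_t-u_t(X_t)\,dt,\qquad
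u_t(x)=u_0(x)+\int_0^tV'(x-X_s)\,ds,\qquad X_0=0,
\end{equation}
where $B$ is a standard Brownian motion on $\R$. It was introduced by
Durrett and Rogers \cite{DR} and is a continuous counterpart of the
``true'' self-avoiding walk \cite{APP}. We assume that
$V(x)=\frac1{2\pi}\int e^{ipx}\hat V(p)dp$, where $\hat V\ge0$ is even and
has finite moments of all orders, and that
\begin{equation}\label{eq:IR}
\hat V(p)=|p|^\al k(p)\quad\text{near }p=0,\qquad
k\text{ smooth},\quad k(0)>0,
\end{equation}
for some $-1<\al<1$. A typical example is $\hat V(p)=|p|^\al e^{-p^2}$.
The initial field $u_0$ is independent of $B$ and has the law $\mu$ of the
centered Gaussian field with covariance $V(x-y)$. It is smooth and grows
sublinearly, so \eqref{eq:X} has a unique global solution. Tarr\`es,
T\'oth and Valk\'o \cite{TTV} discovered that, with this choice, the field
seen from the particle, $\om_t=u_t(X_t+\cdot)$, is stationary in time.

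To explain the expected behavior, set
$$
H=\frac{1-\al}2,\qquad z=2-H=\frac{3+\al}2 .
$$
The average of the field over a length $R$ has size $R^{H-1}$. A drift of
this size needs time $R^z$ to move the particle by $R$, so one expects
$E[X_t^2]\asymp t^{2/z}=t^{4/(3+\al)}$. It was proved in \cite{TTV} that
\begin{equation}\label{eq:TTV}
t^{(5-2\al+\al^2)/4}\lesssim E[X_t^2]\lesssim t^{(3-\al)/2}
\end{equation}
in the sense of Laplace transforms. Giles and Gr\"afner \cite{GG} recently
constructed the process for singular $V$ and obtained the same two
exponents. Both differ from $4/(3+\al)$ for every $\al\in(-1,1)$. For
certain lattice walks with local repulsion, which correspond to $\al=0$,
the local time is Markovian in space. This leads to the exponent and to
the scaling limit; see \cite{T,TW,TV,KP}. The Markov property is lost when
$V$ has a power tail, and we know of no improvement of \eqref{eq:TTV} for
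$\al\ne0$.

Our first result closes the gap for $\al>0$.

\begin{thm}\label{thm:1}
Let $0<\al<1$. There are constants $c,C>0$ such that
$$
c\,t^{4/(3+\al)}\le E[X_t^2]\le C\,t^{4/(3+\al)}
\quad\text{for all }t\ge1 .
$$
\end{thm}

The second result raises the lower exponent in \eqref{eq:TTV} to the
predicted value in the whole range.

\begin{thm}\label{thm:2}
Let $-1<\al<1$. There is $c>0$ such that, for all large $t$,
$$
\frac1t\int_0^tE[X_s^2]\,ds\ge c\,t^{4/(3+\al)} .
$$
\end{thm}

The method for the upper bound comes from the work of Funaki and Quastel
\cite{FQ} on the KPZ equation. They smear the equation so that the kernel
enters the noise once and the nonlinearity twice, and they discretize it
by a scheme that keeps the Gaussian measure invariant. The resulting error
is large at each fixed time, but it is controlled under time average by an
$H_{-1}$ estimate. We treat \eqref{eq:X} in the same way. The field is
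smeared by a kernel $\fa$ and sampled on a lattice. The covariance of the
sampled field, which contains $\fa$ twice, serves as the interaction of a
lattice walk.

Here the choice of $\fa$ matters. For $\al>0$ we can make the interaction
of the walk equal to a discrete fractional Laplacian, which repels at
distance one and attracts at all larger distances. We show that the mean
position of this walk at an exponential time is then nondecreasing in the
starting point. The gradient of the corrector is therefore bounded in
$L^1$, and this gives the sharp exponent. The polymer itself need not be
monotone. Its discrepancy with the walk is a spatial derivative, and it is
handled by the time average.

Some further ideas are borrowed. Couplings of self-interacting walks on
$\Z$ through randomness indexed by local times appear in \cite{HS,BSS}.
Walks with short-range repulsion and a finite attractive tail are studied
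in \cite{ETW}. Monotonicity is behind the exponents for the exclusion
process in \cite{BS}, and exponents are transferred between exclusion
processes by resolvent estimates in \cite{QV}.

\begin{rem}
We do not prove the upper bound for $\al\le0$. For $\al<0$ the tail of $V$
is repulsive and our coupling fails. The stationary initial field is used
throughout. Condition \eqref{eq:IR} is stronger than the condition
$\hat V(p)\asymp|p|^\al$ under which \eqref{eq:TTV} is known.
\end{rem}

Section 2 constructs the approximating walk and estimates its corrector;
the outcome is Theorem \ref{thm:walk}. Section 3 carries these estimates
back to the polymer and proves the two theorems.

\section{Approximating walk}

This section defines the walk, identifies its invariant measure and
studies its resolvent. We assume $0<\al<1$, except in Lemma
\ref{lem:rev}-(1), which holds for all $\al$.

\subsection{Smeared field and the approximating walk}

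The process $b^{-1}X_{b^2t}$ is the polymer with kernel $b^2V(bx)$. Taking
$b$ large, we may assume that \eqref{eq:IR} holds on $[-2\pi,2\pi]$ with
$k$ smooth and positive there.

For $0<\beta<2$, let $Q_\beta$ be the even function on $\Z$ whose Fourier
series is $|2\sin(p/2)|^\beta$. For $n\ne0$ one has
$Q_\beta(n)=-c_\beta\,\Gamma(|n|-\beta/2)/\Gamma(|n|+1+\beta/2)$ with
$c_\beta>0$; see \cite{CRSTV}. Hence
\begin{equation}\label{eq:Q}
\sum_nQ_\beta(n)=0,\qquad |Q_\beta(n)|\le C|n|^{-1-\beta},\qquad
Q_\beta(1)\le Q_\beta(2)\le\cdots\le0 .
\end{equation}
Set $Q=k(0)Q_\al$. Take a smooth even $\rho\ge0$, supported in
$[-4\pi/3,4\pi/3]$, with $\sum_{n}\rho(p+2\pi n)^2=1$, as in Meyer's
construction of wavelets. Define $\fa$ and $\psi$ by
$$
\hat\fa=\rho\,(\hat Q/\hat V)^{1/2},\qquad
\hat\psi=\rho\,(\hat V/\hat Q)^{1/2}.
$$
By \eqref{eq:IR}, both are even Schwartz functions. Their Fourier
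transforms equal $1$ at $0$ and vanish on $2\pi\Z\setminus\{0\}$. In what
follows $j,j'$ denote sites of $\Z$ and $e,e'$ denote edges, that is,
points of $\Z+\hf$. Taking Fourier transforms, one checks that
\begin{equation}\label{eq:kernels}
\begin{gathered}
\sum_e\fa(x-e)=\sum_e\psi(x-e)=1,\qquad
\int\fa(x-e)\psi(x-e')dx=\delta_{ee'},\\
(\fa*V)(e-x)=\sum_{e'}\psi(x-e')Q(e-e'),\qquad
(\fa*\fa*V)(e-e')=Q(e-e').
\end{gathered}
\end{equation}
The smeared field is
\begin{equation}\label{eq:v}
v(e)=\int\fa(x-e)u(x)\,dx .
\end{equation}
Under $\mu$ it has the law $\nu$ of the centered Gaussian field with
covariance $Q(e-e')$. The norm $\|v\|_*=\sup_e|v(e)|/\log(2+|e|)$ has
moments of all orders under $\nu$. We only consider fields with
$\|v\|_*<\infty$.

Put $c_0=Q(0)-Q(1)>0$, $s(r)=\sqrt{c_0+r^2/4}$ and $w(r)=s(r)-r/2$. Then
$w$ is positive and
\begin{equation}\label{eq:w}
w(r)-w(-r)=-r,\qquad w(r)w(-r)=c_0,\qquad -1\le w'(r)<0 .
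\end{equation}
The approximating walk $Y_t$ jumps from $j$ to $j+1$ at rate
$w(v_t(j+\hf))$ and from $j$ to $j-1$ at rate $w(-v_t(j-\hf))$. Its field
is
\begin{equation}\label{eq:vt}
v_t(x+\tfrac12)=v_0(x+\tfrac12)
+\sum_{y\in\Z}\{Q(x+1-y)-Q(x-y)\}\,\ell_t(y),
\end{equation}
where $\ell_t(y)$ is the time spent at $y$ up to time $t$. Let $n_t$ be
the number of jumps up to time $t$. The total jump rate is at most
$C(1+t+\|v_0\|_*)(1+|Y_0|+n_t)^{1/2}$. So there is no explosion, and each
moment of $n_t$ is bounded by a polynomial in $t+|Y_0|+\|v_0\|_*$.

Write $\partial_h$ for the derivative of a function of $v$ in a bounded
direction $h$, and $a_e=\partial_{Q(\cdot-e)}$. The generator of
$(Y_t,v_t)$ is
\begin{equation}\label{eq:L}
\begin{aligned}
\mathsf LF_j={}&w(v(j+\tfrac12))(F_{j+1}-F_j)
+w(-v(j-\tfrac12))(F_{j-1}-F_j)\\
&+(a_{j-\hf}-a_{j+\hf})F_j .
\end{aligned}
\end{equation}

\subsection{Invariant measures}

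Part (1) of the next lemma is due to \cite{TTV}, and lattice versions
appear in \cite{TV,HTV}. We include a proof that covers both processes.

\begin{lem}\label{lem:rev}
{\rm(1)} If $(X_0,u_0)$ is distributed under $dx\otimes\mu$, then
$(X_{t-r},-u_{t-r})_{r\le t}$ has the same law as $(X_r,u_r)_{r\le t}$.\\
{\rm(2)} The same holds for $(Y,v)$ under the product of the counting
measure and $\nu$.
\end{lem}

\begin{proof}
(1) With respect to $\mu(du_0)$ and the Wiener measure started from $dx$,
the density is
$$
\exp\Big\{-\int_0^tu_r(X_r)\circ dX_r+\hf\int_0^tu_r'(X_r)dr
-\hf\int_0^tu_r(X_r)^2dr\Big\}.
$$
The Stratonovich integral is defined pathwise through a primitive of
$u_r$. For a fixed path, $u_t-u_0$ is a Cameron--Martin shift. Changing
the variable from $u_0$ to $u_t$ multiplies the density by
$\exp\int_0^t\langle u_r,\dot u_r\rangle dr$, where the bracket is the
Cameron--Martin product. Since
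$\langle u,V'(\cdot-x)\rangle=-u'(x)$, this reverses the sign of the
middle term. The result is the density of $(X_{t-r},-u_{t-r})$, and this
pair obeys the same rule \eqref{eq:X} for the field.

(2) The density of a path is the product of the rates of its jumps and
$\exp\{-\int_0^t\gamma_{Y_r}(v_r)dr\}$, where $\gamma_j$ is the total jump
rate at $j$. Reversing the path and changing the sign of $v$ leaves the
rate of each jump unchanged. By \eqref{eq:w}, at site $j$ we have
$$
\langle v,\dot v\rangle=v(j-\tfrac12)-v(j+\tfrac12)
=\gamma_j(v)-\gamma_j(-v).
$$
So the same change of variable replaces $\gamma_j(v)$ by $\gamma_j(-v)$.
\end{proof}

In particular both measures are invariant. By translation covariance, when
the particle starts at the origin, the field seen from it is stationary
and has the same reversal symmetry. Also, $X$ has stationary increments.

\subsection{The resolvent equation}

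For $\la>0$, let $\tau$ be an independent exponential time of rate $\la$.
Set
$$
G_j(v)=E[Y_\tau\mid Y_0=j,\ v_0=v],\qquad \chi_j=G_j-j,\qquad
q_e=G_{e+\hf}-G_{e-\hf},
$$
and $s_e=s(v(e))$. From now on $\|\cdot\|$ is the $L^2$ norm. Under $\nu$,
the families $\chi$, $q$ and $v$ are jointly stationary in space, and
$E[q_e]=1$. We write $\|\chi\|$ and $\|q\|$ for $\|\chi_j\|$ and
$\|q_e\|$. Let $\bar G_e$ and $\bar\chi_e$ denote the averages of $G$ and
$\chi$ over the two endpoints of $e$.

\begin{lem}\label{lem:energy}
The function $G_j$ is smooth along bounded directions. It and each of its
derivatives in directions of supremum norm at most one are bounded by a
polynomial in $|j|+\|v\|_*$. We have $\mathsf LG=\la\chi$ and
\begin{equation}\label{eq:en1}
\la\|\chi\|^2+E[s_eq_e(q_e-1)]=-E[v(e)\bar\chi_e].
\end{equation}
If $h\in\ell^2$ and $\Phi=\partial_hG$, then $\sum_j\|\Phi_j\|^2<\infty$
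and
\begin{equation}\label{eq:en2}
\sum_eE[s_e(\partial_hq_e)^2]\le\sum_eh(e)\,
E\big[q_e\{w'(v(e))\Phi_{e-\hf}+w'(-v(e))\Phi_{e+\hf}\}\big].
\end{equation}
\end{lem}

\begin{proof}
All derivatives of $w$ and $\log w$ of positive order are bounded. So an
$n$th directional derivative of the density of a path on $[0,t]$ is at
most $C(1+n_t+t)^n$ times that density. Together with the moment bounds on
$n_t$, this gives the regularity of $G$. The Markov property gives
$\mathsf LG=\la(G-j)$.

By \eqref{eq:w},
$$
(\la-\mathsf L)\chi_j=s_{j+\hf}-s_{j-\hf}
-\tfrac12\{v(j+\tfrac12)+v(j-\tfrac12)\}.
$$
Apply Dynkin's formula to $\chi_{Y_t}(v_t)^2$, which is stationary. This
yields
$$
\la\|\chi\|^2+E[s_e(q_e-1)^2]=-E[s_e(q_e-1)]-E[v(e)\bar\chi_e],
$$
which is \eqref{eq:en1}.

Differentiating the equation for $G$, we get $(\la-\mathsf L)\Phi=F$,
where
$$
F_j=h(e)w'(v(e))q_e+h(e-1)w'(-v(e-1))q_{e-1},\qquad e=j+\tfrac12 .
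$$
Since $\Phi$ grows polynomially, it is the resolvent applied to $F$. The
function $F$ is square integrable for the invariant measure of Lemma
\ref{lem:rev}-(2), and hence so is $\Phi$. Integrating Dynkin's formula
for $\Phi^2$ against this measure gives
$$
\la\sum_j\|\Phi_j\|^2+\sum_eE[s_e(\partial_hq_e)^2]=\sum_jE[\Phi_jF_j],
$$
and \eqref{eq:en2} follows.
\end{proof}

The goal of this section is the following static estimate. Its constants
do not depend on $R$.

\begin{thm}\label{thm:walk}
Let $R\in\{1,2,4,\dots\}$ and $\la=R^{-z}$.\\
{\rm(1)} We have $\|\chi\|\le CR$ and $\|q\|^2\le CR^H$.\\
{\rm(2)} For all $e,e',j,j'$,
\begin{gather*}
\|s_eq_e\|+\|a_{e'}q_e\|\le C\|q\|,\\
\|a_eG_j-a_{e'}G_{j'}\|\le
C\big(1+\operatorname{diam}\{e,e',j,j'\}\big)\|q\| .
\end{gather*}
\end{thm}

\subsection{Monotonicity in the starting point}

The key to Theorem \ref{thm:walk} is the sign of $q$.

\begin{prop}\label{prop:mono}
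For every $v$, $e$ and $\la$, we have $q_e(v)\ge0$.
\end{prop}

\begin{proof}
We couple two walks $A$ and $B$ with the same initial field and with
$Y_0^B=Y_0^A+1$. They will be compared at different times. Paths are right
continuous.

\medskip\noindent
{\it Step 1. Construction.}
Attach to each edge $e=x+\hf$ a Poisson process $\Pi_e$ of unit intensity
on $(0,\infty)^2$ and a uniform variable $\xi_e$ on $(0,1)$, all
independent. A \emph{run} on $e$ is a maximal time interval that the walk
spends to the right of $e$. The value of $\ell(x)$ is constant during a
run and is called its \emph{base}. Each run has a threshold $\xi$ and a
weight $m$, given by these rules.
\begin{itemize}
\item Suppose that the walk is at $x$ and $\ell(x)$ reaches $a$, where
$(a,\xi)\in\Pi_e$. If $\xi<w(v(e))$, the walk jumps to $x+1$ and starts a
run with threshold $\xi$ and initial weight $w(v(e))$.
\item A walk that starts to the right of $e$ begins in a run with base
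$0$, threshold $\xi_e$ and initial weight $1$.
\item The weight obeys $\dot m=-w(-v(e))m$ while the walk is at $x+1$, and
is constant otherwise. When $m$ reaches $\xi$, the walk jumps to $x$.
\end{itemize}
Given the past, the threshold of a current run is uniform on $(0,m)$. So
the jump rates are the required ones. We use the same $\Pi_e$ and $\xi_e$
for $A$ and $B$.

During a run with positive base,
\begin{equation}\label{eq:weight}
m\le w(v(e)).
\end{equation}
Indeed, equality holds at the start. While the walk is at $x+1$ we have
$\dot v(e)=c_0$, so \eqref{eq:w} gives
$\frac d{dt}\log w(v(e))\ge-w(-v(e))$. While it is further to the right,
$v(e)$ does not increase, by \eqref{eq:Q} and \eqref{eq:vt}.

Call the first coordinates of the points of $\Pi_{y+\hf}$ the
\emph{marks} at $y$. They form a countable set. Given $\Pi_{y+\hf}$, jumps
from $y$ to $y-1$ still have a finite rate in the clock $\ell(y)$. So,
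almost surely, at each such jump $\ell(y)$ is positive and is not a mark.
This has the following consequence.
\begin{quote}
(O) If $B$ is to the left of $y$ at time $t$ or $t-$, then $\ell_t^B(y)$
is not the base of any run of $A$ on $y+\hf$.
\end{quote}
In fact, if $B$ has spent time at $y$, it last left $y$ by a jump to the
left, whereas a base is a mark or $0$. Otherwise $B$ started to the left
of $y$. Then so did $A$, and $0$ is not a base.

\medskip\noindent
{\it Step 2. Comparison of the fields.}
For times $r,t$ put $d=\ell_t^B-\ell_r^A$. Call $(r,t)$ an
\emph{inversion} if $d(x)>0>d(x+1)$ for some $x$. Suppose that
$[0,r]\times[0,t]$ contains no inversion. We claim:
\begin{itemize}
\item[(i)] If $d(y)\ge0$ and $\ell_t^B(y)$ is not the base of a run of $A$
on $y+\hf$, then $d(y+1)\ge0$.
\item[(ii)] If $d(y)\le0$ and $Y_r^A>y$, then $d(y-1)\le0$.
\end{itemize}
Suppose that (i) fails. Let $r'\le r$ be the first time at which
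$\ell^A(y+1)$ reaches the value $\ell_r^A(y+1)>0$. Then $\ell_{r'}^A(y)$
is a base and is at most $\ell_t^B(y)$. By the hypothesis it is strictly
smaller, so $(r',t)$ is an inversion.

Suppose that (ii) fails. Let $t'\le t$ be the first time at which
$\ell^B(y-1)$ reaches the value $\ell_t^B(y-1)>0$. Then
$\ell_{t'}^B(y)\le\ell_r^A(y)$, and the right side is the base of the
current run of $A$. By (O) the inequality is strict, so $(r,t')$ is an
inversion. This proves the claim.

Now assume in addition that
\begin{equation}\label{eq:meet}
\begin{gathered}
d(x)=d(x+1)=0,\qquad Y_r^A=x+1,\qquad Y_t^B\le x+1,\\
\ell_t^B(x+1)\text{ is not the base of a run of $A$ on }x+\tfrac32 .
\end{gathered}
\end{equation}
Using (i), (ii) and (O) repeatedly, we see that $d\ge0$ to the right of
$x+1$ and $d\le0$ to the left of $x$. The coefficient of $\ell_t(y)$ in
\eqref{eq:vt} is nonpositive for $y>x+1$ and nonnegative for $y<x$.
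Therefore
\begin{equation}\label{eq:order}
v_t^B(x+\tfrac12)\le v_r^A(x+\tfrac12).
\end{equation}

\medskip\noindent
{\it Step 3. There is no inversion.}
For each $x$, each walk traces a staircase $(\ell(x),\ell(x+1))$ starting
from the origin of the plane. Call $(r,t)$ a \emph{crossing} at $x$ if
$d(x)=d(x+1)=0$, $Y_r^A=x+1$ and $Y_t^B=x$. This means that $A$ leaves a
common point of the staircases vertically and $B$ leaves it horizontally.

Suppose that $(r_1,t_1)$ is an inversion at $x$. Parametrize both
staircases by $\ell(x)+\ell(x+1)$, up to the smaller of the two final
values. At that value the staircase of $A$ is strictly above that of $B$.
Their last common point thus gives a crossing $(r,t)$ with $r<r_1$ and
$t<t_1$. The staircases have finitely many segments, so
$[0,r_1]\times[0,t_1]$ contains finitely many crossings, at all sites
together. Choose one, $(r,t)$, with $r$ minimal, and call its site $x$.
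Then $[0,r]\times[0,t]$ contains no inversion.

Let $e=x+\hf$ and let $(a,b)$ be the common point. At time $r$ the walk
$A$ is in a run on $e$ with base $a$, threshold $\xi$ and weight
$m_r^A>\xi$. There are two cases.

First suppose that $B$ has no run on $e$ with base $a$. Then $a>0$, since
an initial run of $A$ is also one of $B$. Hence $(a,\xi)\in\Pi_e$. The walk
$B$ does not jump to the left at a mark, so it examines this point exactly
at time $t$, and it does not jump. By (O), condition \eqref{eq:meet}
holds. Then \eqref{eq:order} and \eqref{eq:weight} give
$$
\xi\ge w(v_t^B(e))\ge w(v_r^A(e))\ge m_r^A>\xi,
$$
which is impossible.

Next suppose that $B$ has a run on $e$ with base $a$. It has the same
threshold $\xi$, and it ends when $\ell^B(x+1)=b$. Let $b_0$ be the value
of $\ell^B(x+1)$ at its start. The run of $A$ starts at a level at most
$b_0$. This is clear if $a=0$. If $a>0$, a higher level would produce an
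inversion between a time just before the run of $A$ and the start of the
run of $B$. So we may regard both weights as functions of the level
$\ell(x+1)\in[b_0,b]$.

At level $b_0$ we have $m^B\ge m^A$. If $a=0$, both equal $1$. If $a>0$,
then \eqref{eq:meet} holds by (O), and we use \eqref{eq:order} and
\eqref{eq:weight}. At almost every level in $(b_0,b)$, condition
\eqref{eq:meet} holds at the times when the two walks pass that level. So
$w(-v^B(e))\le w(-v^A(e))$ there, and $\log m^B$ decreases no faster than
$\log m^A$. At level $b$ we obtain $\xi=m^B\ge m^A>\xi$, again a
contradiction.

\medskip\noindent
{\it Step 4. The exponential time.}
Let $(\zeta_x)_{x\in\Z}$ be independent exponential variables of rate
$\la$, common to both walks. Stop each walk when $\ell(x)$ first reaches
$\zeta_x$ for some $x$. Since $\sum_x\ell_t(x)=t$, the stopping time is
exponential of rate $\la$ and independent of the path. Suppose that $B$
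stops at $x$ and $A$ stops at $y>x$. At the two stopping times we have
$d(x)>0>d(y)$ almost surely. There is no inversion, so $d(x+1)\ge0$. Then
(i) and (O) give $d\ge0$ at all sites to the right of $x$, a
contradiction. Hence $A$ stops weakly to the left of $B$, and taking
expectations completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:walk}}

\noindent
{\it Proof of }(1).
Fix $e$, and for $n\ge1$ set
$$
S_n=\sum_{i=0}^{n-1}v(e-i),\qquad I_n=\frac1nE[S_n\bar\chi_e],\qquad
q^{(n)}=\frac{\bar G_{e+n}-\bar G_e}n .
$$
The variable $S_n$ is centered Gaussian, and the form of $\hat Q$ gives
$\|S_n\|\le Cn^H$. By stationarity,
$$
I_{2n}-I_n=\frac1{2n}E[S_n(\bar\chi_{e+n}-\bar\chi_e)]
=\hf E[S_nq^{(n)}].
$$
Proposition \ref{prop:mono} shows that $E|q^{(n)}|=E[q^{(n)}]=1$. We also
have $\|q^{(n)}\|\le1+2\|\chi\|/n$. Interpolating between $L^1$ and $L^2$
and using H\"older's inequality, we get
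$$
|I_{2n}-I_n|\le Cn^H(1+\|\chi\|/n)^{H/2}.
$$
Sum this over $n=1,2,4,\dots,R/2$, and note that
$|I_R|\le CR^{H-1}\|\chi\|$. This gives
$$
|E[v(e)\bar\chi_e]|=|I_1|\le CR^H(1+\|\chi\|/R).
$$
Since $q(q-1)\ge\hf(q^2-1)$, $s_e\ge\sqrt{c_0}$ and $\la=R^{H-2}$, the
identity \eqref{eq:en1} implies
$$
R^H(\|\chi\|/R)^2+\tfrac12\sqrt{c_0}\,\|q\|^2\le CR^H(1+\|\chi\|/R).
$$
Both bounds in (1) follow.

\medskip\noindent
{\it Proof of }(2).
Fix an edge $e_0$. Put $A(n)=a_{e_0+n}q_{e_0}$ and $N=\sup_n\|A(n)\|$. By
stationarity and Lemma \ref{lem:energy} with $h=Q(\cdot-e_0)$, we have
$\sum_n\|A(n)\|^2<\infty$. We first bound all the quantities in (2) by
$N+\|q\|$.

Let $a_e^*=v(e)-a_e$. Gaussian integration by parts gives
$\|a_e^*F\|^2=\|a_eF\|^2+Q(0)\|F\|^2$. Hence
\begin{equation}\label{eq:sq}
\|s_eq_e\|\le C(N+\|q\|).
\end{equation}
By (1), $\la\|\chi\|\le C\le C\|q\|$. We have $w(\pm r)\le2s(r)$, so the
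equation $\mathsf LG=\la\chi$ and \eqref{eq:L} give
$$
\|a_{j+\hf}G_j-a_{j-\hf}G_j\|\le C(N+\|q\|).
$$
Also $\|a_eG_{j+1}-a_eG_j\|\le N$ for all $e$ and $j$. Chaining these two
bounds, we obtain
\begin{equation}\label{eq:chain}
\|a_eG_j-a_{e'}G_{j'}\|\le
C\big(1+\operatorname{diam}\{e,e',j,j'\}\big)(N+\|q\|).
\end{equation}

It remains to prove $N\le C\|q\|$. Let $\beta=1-\al/2$ and
$\theta=Q_{\beta/2}$. We apply \eqref{eq:en2} with
$h=(\theta*Q)(\cdot-e_0)$, for which
$\partial_h=\sum_n\theta(n)a_{e_0+n}$. By stationarity, the left side is
at least $\sqrt{c_0}\sum_n\|(\theta*A)(n)\|^2$. Since $\beta<1$, the
function $\hat\theta^{-2}$ is integrable on $[-\pi,\pi]$. Fourier
inversion for the $L^2(\nu)$-valued sequence $A$, Schwarz's inequality and
Plancherel's identity give
$$
N^2\le C\Big(\int_{-\pi}^\pi\|\hat A(p)\|\,dp\Big)^2
\le C\sum_n\|(\theta*A)(n)\|^2 .
$$
Again by stationarity, the right side of \eqref{eq:en2} equals
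$\sum_nK(n)b(n)$, where
\begin{gather*}
K=\theta*\theta*Q=k(0)Q_{1+\al/2},\\
b(n)=E\big[q_{e_0}\{w'(v(e_0))\,a_{e_0+n}G_{e_0-\hf}
+w'(-v(e_0))\,a_{e_0+n}G_{e_0+\hf}\}\big].
\end{gather*}
By \eqref{eq:Q}, $\sum_nK(n)=0$, and $\sum_n|n||K(n)|<\infty$ because
$\al>0$. By \eqref{eq:chain},
$|b(n)-b(0)|\le C|n|\,\|q\|(N+\|q\|)$. We conclude that
$N^2\le C\|q\|(N+\|q\|)$, that is, $N\le C\|q\|$. In view of \eqref{eq:sq}
and \eqref{eq:chain}, this proves (2).\qed

\section{Return to the polymer and proofs of Theorems \ref{thm:1} and
\ref{thm:2}}

We now interpolate $G$ to a function of the position and the field of the
polymer. The generator of the polymer maps this function to a small term
plus a spatial derivative. The derivative is estimated under time average.
Sections \ref{sec:eq} and \ref{sec:avg} assume $0<\al<1$.

\subsection{The equation for the interpolated corrector}\label{sec:eq}

For a function of $u$, let $\mathsf a_x$ be the derivative in the
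direction $V(\cdot-x)$, and let $\mathsf a_x^*=u(x)-\mathsf a_x$. The
field moves in the direction $-\partial_xV(\cdot-x)$. So the generator of
$(X_t,u_t)$ can be written as
\begin{equation}\label{eq:gen}
\mathcal Lg=\partial_x\big(\tfrac12\partial_xg-\mathsf a_xg\big)
-\mathsf a_x^*\partial_xg .
\end{equation}
The walk has the same structure. Put $b_e=a_e\bar G_e$ and
$r_e=a_e^*q_e$. Rearranging \eqref{eq:L}, we find, for $e=j+\hf$,
\begin{equation}\label{eq:lat}
\la\chi_j=\mathsf LG_j=(s_eq_e-b_e)-(s_{e-1}q_{e-1}-b_{e-1})
-\tfrac12(r_e+r_{e-1}).
\end{equation}

We regard $G_j$ as a function of $u$ through \eqref{eq:v}. By
\eqref{eq:kernels}, on such functions
\begin{equation}\label{eq:ax}
\mathsf a_x=\sum_e\psi(x-e)a_e,\qquad
\int\fa(x-e)\,\mathsf a_x^*\,dx=a_e^* .
\end{equation}
Let $\fa_1=\fa*1_{[-1/2,1/2]}$ and $\fa_2=\fa_1*1_{[-1/2,1/2]}$. The
integer translates of each of them sum to $1$. Define
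$$
g(x,u)=\sum_j\fa_1(x-j)G_j .
$$
Summation by parts and the evenness of $\fa_1$ give
$$
\partial_xg=\sum_e\fa(x-e)q_e,\qquad g-x=\sum_j\fa_1(x-j)\chi_j .
$$

\begin{prop}\label{prop:flux}
Let $\la=R^{-z}$ be as in Theorem \ref{thm:walk}. Then
$$
\mathcal Lg=\la(g-x)+\partial_xJ,
$$
where $J(x+1,u(\cdot-1))=J(x,u)$, the norm $\|\partial_xJ\|$ is bounded in
$x$, and
$$
\|g-x\|\le CR,\qquad \|\partial_xg\|+\|J\|\le CR^{H/2}
$$
in $L^2(\mu)$, uniformly in $x$ and $R$.
\end{prop}

\begin{proof}
Multiply \eqref{eq:lat} by $\fa_1(x-j)$ and sum over $j$. With
$\tilde\fa(x)=\hf\{\fa_1(x+\hf)+\fa_1(x-\hf)\}$, we obtain
$$
\la(g-x)=\partial_x\sum_e\fa_2(x-e)(s_eq_e-b_e)
-\sum_e\tilde\fa(x-e)r_e .
$$
Subtracting this from \eqref{eq:gen} gives the equation, with
$J=J_1+J_2+J_3$ and
\begin{align*}
J_1&=\tfrac12\partial_xg-\sum_e\fa_2(x-e)s_eq_e,\\
J_2&=\sum_e\fa_2(x-e)\,a_e\bar G_e
-\sum_{e,j}\psi(x-e)\fa_1(x-j)\,a_eG_j,\\
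J_3&=\sum_e\int_{-\infty}^x
\{\tilde\fa(y-e)r_e-\fa(y-e)\,\mathsf a_y^*q_e\}\,dy .
\end{align*}
The bounds on $g-x$, $\partial_xg$ and $J_1$ follow directly from Theorem
\ref{thm:walk}.

In $J_2$, the weights in each of the two sums add up to $1$. We may
therefore subtract from every term the same variable $a_{e'}G_{j'}$, with
$e'$ and $j'$ within distance $1$ of $x$. The weights decay rapidly, so
Theorem \ref{thm:walk}-(2) gives $\|J_2\|\le C\|q\|$.

For $J_3$, Gaussian integration by parts, \eqref{eq:ax} and Theorem
\ref{thm:walk}-(2) give
$$
\|\mathsf a_y^*q_e\|^2=\|\mathsf a_yq_e\|^2+V(0)\|q\|^2\le C\|q\|^2,
\qquad \|r_e\|\le C\|q\| .
$$
So the norm of the integrand is at most $C\|q\|(1+|y-e|)^{-3}$. By
\eqref{eq:ax} and $\int\tilde\fa=1$, its integral over $\R$ vanishes.
Hence the $e$th term has norm at most $C\|q\|(1+|x-e|)^{-2}$, and
$\|J_3\|\le C\|q\|$.

Finally $\|q\|\le CR^{H/2}$. The bound on $\partial_xJ$ follows by
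differentiating the same rapidly convergent sums.
\end{proof}

\subsection{Time average of the error term}\label{sec:avg}

Let $\nabla$ be the generator of the spatial shifts on $L^2(\mu)$. The next
lemma is the standard forward--backward martingale estimate; see
\cite[Lemma 2.4]{KLO} and \cite{FQ,TTV}.

\begin{lem}\label{lem:KV}
For $J$ in the domain of $\nabla$,
$$
E\Big[\Big(\int_0^t\nabla J(\om_r)\,dr\Big)^2\Big]\le4t\|J\|^2 .
$$
\end{lem}

\begin{proof}
On smooth cylinder functions $F$ with bounded derivatives, the generator
of $\om_t$ is $\hf\nabla^2+\mathcal A$. Here $\mathcal A$ is of first
order and changes sign under $\om\mapsto-\om$. By Lemma \ref{lem:rev}, the
reversed process has generator $\hf\nabla^2-\mathcal A$. Adding It\^o's
formulas for the two processes expresses $-\int_0^t\nabla^2F(\om_r)dr$ as
the sum of a forward and a backward martingale, each of variance
$t\|\nabla F\|^2$. This proves the bound for $J=\nabla F$.

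Such $F$ form a dense shift invariant class, and thus a core for
$\nabla^2$. By the spectral theorem, the component of $J$ orthogonal to
$\ker\nabla$ is a limit of functions $\nabla F$ in the graph norm of
$\nabla$. The general case follows.
\end{proof}

\begin{cor}\label{cor:upper}
We have $E[X_r^2]\le Ct^{2/z}$ whenever $t\ge1$ and $0\le r\le t$.
\end{cor}

\begin{proof}
Choose a power $R$ of $2$ with $(R/2)^z<t\le R^z$. We average Proposition
\ref{prop:flux} over the position of the lattice, setting
$$
f(\om)=\int_0^1\{g(y,\om(\cdot-y))-y\}\,dy,\qquad
\bar J(\om)=\int_0^1J(y,\om(\cdot-y))\,dy .
$$
Since $\mathcal L$ commutes with translations, it maps
$x+f(u(x+\cdot))$ to $(\la f+\nabla\bar J)(u(x+\cdot))$. Moreover
$\|f\|\le CR$ and $\|1+\nabla f\|+\|\bar J\|\le CR^{H/2}$.

The smeared field \eqref{eq:v} of the polymer moves along a $C^1$ curve in
bounded directions. So Lemma \ref{lem:energy} justifies It\^o's formula:
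$$
X_r=f(\om_0)-f(\om_r)+\int_0^r(1+\nabla f)(\om_{r'})\,dB_{r'}
+\int_0^r(\la f+\nabla\bar J)(\om_{r'})\,dr' .
$$
By stationarity and Lemma \ref{lem:KV},
$$
\|X_r\|\le C\big(R+\la tR+\sqrt t\,R^{H/2}\big)\le CR,
$$
because $\la t\le1$ and $z+H=2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Let $-1<\al<1$. The idea is that a particle confined to a region of size
$R$ for a time much longer than $R^z$ would change the field by more than
stationarity allows.

Take a real even Schwartz function $F$ with $F(0)=1$ and with $\hat F$
supported in $\{1\le|p|\le2\}$. Then $F(x)\ge1-Cx^2$. For large $R$,
condition \eqref{eq:IR} provides a real Schwartz function $F_R$ such that
$$
\int F_R(y)V'(y-x)\,dy=F(x/R),\qquad
|\hat F_R(p)|=\frac{R|\hat F(Rp)|}{|p|\hat V(p)} .
$$
Put $Z_t(x)=\int F_R(y-x)u_t(y)dy$. By \eqref{eq:X},
\begin{equation}\label{eq:Z}
Z_t(0)-Z_0(0)=\int_0^tF(X_r/R)\,dr .
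\end{equation}
Since $\om_t$ has law $\mu$, the field $Z_t(X_t+\cdot)$ is stationary
Gaussian. Its variance is at most $CR^{2z}$, and that of its derivative is
at most $CR^{2z-2}$. Therefore
$$
E\Big[\sup_{|x|\le R}|Z_t(X_t+x)|\Big]\le CR^z .
$$
On the event $\{|X_t|\le R\}$ this supremum bounds $|Z_t(0)|$. So
\eqref{eq:Z} and Markov's inequality give
\begin{equation}\label{eq:confine}
P\Big(|X_t|\le R,\ \int_0^tF(X_r/R)\,dr\ge\frac t2\Big)
\le\frac{C_1R^z}t .
\end{equation}

For large $t$, choose $R$ by $t=2C_1R^z$, and let
$D=\frac1t\int_0^tE[X_r^2]dr$. Average the inequality
$X_t^2\le2X_r^2+2(X_t-X_r)^2$ over $r\in[0,t]$. As the increments are
stationary, this gives $E[X_t^2]\le4D$. Using also $F(x)\ge1-Cx^2$, we see
that the event in \eqref{eq:confine} has probability at least
$1-CD/R^2$. But this probability is at most $\hf$. Hence $D\ge cR^2$,
which is the assertion.\qed

\subsection{Proof of Theorem \ref{thm:1}}

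The upper bound is Corollary \ref{cor:upper}. For the lower bound, let
$t\ge1$ and let $n$ be a large integer. Theorem \ref{thm:2} gives a time
$r\le nt$ with $\|X_r\|\ge c_1(nt)^{1/z}$. Divide $[0,r]$ into at most $n$
intervals of length $t$ and one shorter interval. By the stationarity of
the increments and Corollary \ref{cor:upper},
$$
c_1n^{1/z}t^{1/z}\le n\|X_t\|+C_2t^{1/z}.
$$
Fix $n$, independently of $t$, so large that $c_1n^{1/z}\ge2C_2$. Then
$\|X_t\|\ge(C_2/n)\,t^{1/z}$. Since $2/z=4/(3+\al)$, the proof is
complete.\qed

\end{document}
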